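\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CP}{\mathbb{C}{\rm P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\cl}[1]{\langle #1\rangle}

\begin{document}

\title{Symplectic Fano $8$-manifolds fibred over surfaces of high genus}
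\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every sufficiently large $g$ there are infinitely many symplectic Fano $8$-manifolds with the fundamental group of a closed surface of genus $g$. They have Todd genus $1-g$ and unbounded degree $c_1^4$. Thus simple connectedness, the identity ${\rm Td}=1$ and boundedness all fail for symplectic Fano manifolds from dimension $8$ on. The examples are new symplectic forms on projective toric bundles over curves. They come from an inequality between commutators in the Hamiltonian group of the fibre, which we prove using the lantern relation, symplectic quasi-states and the Hahn--Banach theorem. We also show that no symplectic Fano $6$-manifold is a Hamiltonian fibration over a surface of positive genus.
\end{abstract}

\tableofcontents

\section{Introduction}

A closed connected symplectic manifold $(M,\omega)$ is \emph{symplectic Fano} if $[\omega]=c_1(M)$ in $H^2(M,\R)$. A complex Fano manifold is simply connected and has Todd genus $1$, and in each dimension there are only finitely many deformation types \cite{KMM}. One would like to know which of these facts are consequences of the equation $[\omega]=c_1(M)$ alone.

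In dimension $4$ all of them are, since every symplectic Fano $4$-manifold is symplectomorphic to a del Pezzo surface (see \cite{OO,Sa}). In dimension $6$, Lindsay and Panov \cite{LP} proved simple connectedness and ${\rm Td}=1$ in the presence of a Hamiltonian circle action, as a step towards a conjecture of Fine and Panov \cite{FP2}. For results with larger tori see \cite{SS,KSZ}. In the opposite direction, Fine and Panov \cite{FP1} showed that Reznikov's twistor spaces of hyperbolic manifolds \cite{Re} give symplectic Fano manifolds with infinite fundamental group and arbitrarily large degree $c_1^n$. These start in dimension $12$. The following question is left; its second half is asked in \cite[Section 1.5]{FP1}.

\begin{question}\label{question}
What is the least dimension in which a symplectic Fano manifold can fail to be simply connected? What is the least dimension in which the degree is unbounded?
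\end{question}

To our knowledge the best upper bound in the literature is $12$ in both cases (see the introductions of \cite{KW,KSZ}). We show that both phenomena occur in dimension $8$, so that only dimension $6$ remains undecided.

Let $\Sigma_g$ be a smooth projective curve of genus $g$, and let $\cO(1,k)$ be a line bundle of bidegree $(1,k)$ on $\CP^1\times\Sigma_g$. Consider the projective fourfold
$$M_{g,k}=\PP\big(\cO\oplus\cO(1,k)\big)\times\CP^1.$$
It fibres over $\Sigma_g$ with fibre $F=\mathbb F_1\times\CP^1$, where $\mathbb F_1$ is the blow-up of $\CP^2$ at a point.

\begin{theorem}\label{main}
There is a constant $C$ such that for all integers $g\ge C$ and $k\ge Cg$ the manifold $M_{g,k}$ has a symplectic form $\Omega$ with $[\Omega]=c_1(M_{g,k},\Omega)$. This form is deformation equivalent to a K\"ahler form of $M_{g,k}$.
\end{theorem}

Our proof does not give a value for $C$. The theorem has the following consequences, proven in Section \ref{proofsec}.

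\begin{corollary}\label{maincor}
\begin{enumerate}
\item For each $g\ge C$ there are infinitely many homotopy types of symplectic Fano $8$-manifolds with fundamental group $\pi_1(\Sigma_g)$, Todd genus $1-g$ and $b_2=4$. Their degrees $c_1^4$ are unbounded.
\item Every integer $b\ge4$ is the second Betti number of a symplectic Fano $8$-manifold.
\item For each $g\ge C$ and $n\ge5$ there are symplectic Fano $2n$-manifolds with a Hamiltonian circle action, fundamental group $\pi_1(\Sigma_g)$, Todd genus $1-g$ and arbitrarily large degree.
\end{enumerate}
\end{corollary}

{\bf Dimension $6$.} Most of the work in \cite{LP} goes into excluding $6$-manifolds that behave like del Pezzo fibrations over a surface of positive genus. Our examples are exactly of this kind, in the next dimension. Let us call a symplectic manifold a \emph{Hamiltonian fibration} over $\Sigma_g$ if it is a smooth fibre bundle over $\Sigma_g$ with connected symplectic fibres, and the connection symplectically orthogonal to the fibres has Hamiltonian holonomy. The manifolds $(M_{g,k},\Omega)$ have this property, and in this class dimension $8$ is optimal.

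\begin{theorem}\label{six}
No symplectic Fano $6$-manifold is a Hamiltonian fibration over a surface of positive genus.
\end{theorem}

\subsection{Commutators, quasi-states and the proof of Theorem \ref{main}}

Give $F$ the toric symplectic form $\omega$ in the class $c_1(F)$. Its moment map $\mu$ has image
\begin{equation}\label{polytope}
\Delta=\{(x,y,z)\in\R^3:\ x\ge-1,\ y\ge-1,\ |x+y|\le1,\ |z|\le1\}.
\end{equation}
We regard functions on $\Delta$ as functions on $F$, and put $u=x+y$. The function $u$ generates the circle action that rotates the fibres of $\mathbb F_1\to\CP^1$.

{\bf Commutators.} A Hamiltonian $H$ on $F$ defines an element $\cl H$ of the group $\cG=\widetilde{\Ham}(F)\times\R$, and non-negative Hamiltonians define a preorder on this group. If
\begin{equation}\label{goal}
\cl{ku-c}\ \ge\ \text{a product of $g$ commutators, for some $c>2g-2$,}
\end{equation}
then $M_{g,k}$ is symplectic Fano. This is an instance of the relation between commutators and fibrations over surfaces developed by Entov \cite{En}, following an idea of Lalonde; see also \cite{LT}.

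Inequality (\ref{goal}) asks each commutator to absorb a constant larger than $2$. Milnor's flat plane bundles \cite{Mi} suggest that a commutator can absorb up to $1$ for each complex dimension of the fibre, so three complex dimensions should suffice. Wu \cite{Wu} recently used this effect for flat torus bundles, to obtain aspherical manifolds with $c_1\cdot[\omega]^{n-1}>0$. Those manifolds have $c_1^2=0$ and are not Fano.

{\bf The lantern relation.} For a function $f$ on $\Delta$ and $\lambda\in[0,1]$ write
$$\bar f(\lambda)=\frac18\sum_v f(\lambda v),$$
where the sum is over the eight vertices of $\Delta$. We call the segments from $0$ to the vertices \emph{vertex rays}. Performing the lantern relation simultaneously in the three factors of a polydisc in $F$ gives the following estimate. What matters in it is that $224>2\cdot111$.

\begin{theorem}\label{lantern}
There are a smooth function $f$ on $\Delta$ and a product $\bw\in\cG$ of $111$ commutators such that $\cl f\le\bw$ and $\bar f(\lambda)\ge224$ for $0\le\lambda\le\frac1{11}$.
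\end{theorem}

{\bf Quasi-states.} The function $f$ is large only near the centre of $\Delta$. The deficit elsewhere has to be made up by $ku$, which has positive mean. We do this by duality, in the spirit of Bavard \cite{Ba}. If (\ref{goal}) never holds, the Hahn--Banach theorem produces a $\Ham(F)$-invariant symplectic quasi-state $\zeta$ with $\zeta(u)\le0$ and $\zeta(f)\le 222$. The next result rules this out.

\begin{theorem}\label{states}
Let $\zeta$ be an invariant quasi-state on $F$ with $\zeta(u)\le0$. Then there is a probability measure $\kappa$ on $[0,\frac1{11}]$ such that $\zeta(f)=\int\bar f\,d\kappa$ for all smooth functions $f$ on $\Delta$.
\end{theorem}

The symmetric probes of Abreu, Borman and McDuff \cite{ABM} and Brendel \cite{Br} force $\zeta$ onto the vertex rays. They can do no more, because $\bar u=0$. (On $S^2$ there do exist invariant quasi-states that average over two parallels \cite{CGH,PS}.) To exclude $\lambda>\frac1{11}$ we build a long probe, in the sense of McDuff \cite{Mc}, which turns three corners by passing through Chekanov tori.

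{\bf Outline of the paper.} Section \ref{prelimsec} fixes notation and collects known tools. Section \ref{formsec} turns (\ref{goal}) into a symplectic form. Theorems \ref{lantern} and \ref{states} are proven in Sections \ref{lanternsec} and \ref{statesec}, and are combined in Section \ref{proofsec}. Section \ref{sixsec} proves Theorem \ref{six}. It is the only place where Floer theory is used, and the other sections do not depend on it.

\section{Preliminaries}\label{prelimsec}

Circles are parametrised by $\R/\Z$, and Hamiltonian vector fields are defined by $\iota_X\omega=dH$. On $\C$ we use polar coordinates $(r,\theta)$ with $r=\pi|\xi|^2$ and area form $dr\wedge d\theta$, and we write $D(A)=\{r<A\}$.

We use the following standard consequences of Moser's argument and Smale's theorem \cite{Sm}. The group of compactly supported area-preserving diffeomorphisms of $D(A)$ is contractible, and equals $\Ham_c(D(A))$. It acts transitively on the symplectic embeddings of a given closed disc into $D(A)$. In particular, embedded circles that bound equal areas are Hamiltonian isotopic.

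\subsection{The group of Hamiltonians}

Let $(Y,\omega)$ be a closed connected symplectic manifold, and let $\phi^t_H$ be the flow of $H:[0,1]\times Y\to\R$. Hamiltonians form a group under
$$(H\#K)_t=H_t+K_t\circ(\phi^t_H)^{-1},$$
and $H\#K$ generates $\phi_H^t\phi_K^t$. Put $\cG(Y)=\widetilde{\Ham}(Y)\times\R$. Let $\cl H\in\cG(Y)$ consist of the class of the path $\phi^t_H$ and of the mean of $H$ over $[0,1]\times Y$. The map $H\mapsto\cl H$ is a surjective homomorphism.

Write $\ba\le\bb$ if $\ba^{-1}\bb=\cl P$ for some $P\ge0$. The following facts are immediate from the definitions.
\begin{itemize}
\item The conjugates of $\cl H$ are the elements $\cl{H\circ\phi}$ with $\phi\in\Ham(Y)$. Hence $\le$ is a preorder invariant under left and right multiplication.
\item If $H\le K$ pointwise, then $\cl H\le\cl K$.
\item If $H$ and $K$ are autonomous and Poisson commute, then $\cl{H+K}=\cl H\cl K$. Constants give central elements.
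\end{itemize}
Recall also that, in any group, conjugating one factor of a product or swapping two adjacent factors multiplies the product by a single commutator.

\subsection{Quasi-states and negligible sets}

The following notion is due to Entov and Polterovich \cite{EP2}.

\begin{definition}
An \emph{invariant quasi-state} on $Y$ is a map $\zeta:C^\infty(Y)\to\R$ such that $\zeta(1)=1$, and
\begin{enumerate}
\item $\zeta(H)\le\zeta(K)$ if $H\le K$;
\item $\zeta(aH+bK)=a\zeta(H)+b\zeta(K)$ for $a,b\in\R$ if $\{H,K\}=0$;
\item $\zeta(H\circ\phi)=\zeta(H)$ for $\phi\in\Ham(Y)$.
\end{enumerate}
A compact set $X\subset Y$ is \emph{negligible} for $\zeta$ if there is a smooth $H\ge0$, positive on $X$, with $\zeta(H)=0$.
\end{definition}

Compact subsets and Hamiltonian images of negligible sets are negligible.

\begin{lemma}\label{negligible}
Let $W\subset Y$ be open.
\begin{enumerate}
\item Let $\Phi:W\to B$ be a proper smooth map to an open subset of $\R^m$, with Poisson commuting components. If all the fibres over a compact set $Q\subset B$ are negligible, then $\Phi^{-1}(Q)$ is negligible.
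\item Let a torus act on $W$ in a Hamiltonian way. Suppose that it acts freely on a level set $N$ of the moment map, and that the reduced space is a disc $D(A)$. Let two embedded circles in $D(A)$ bound equal areas. If the preimage in $N$ of one of them is negligible, then so is the preimage of the other.
\end{enumerate}
\end{lemma}

\begin{proof}
1. For $q\in Q$ let $H_q\ge0$ be positive on $\Phi^{-1}(q)$, with $\zeta(H_q)=0$. By properness there is a bump function $\beta_q\ge0$ on $B$ with $\beta_q(q)>0$ and $\beta_q\circ\Phi\le H_q$. Extend $\beta_q\circ\Phi$ by zero; then $\zeta(\beta_q\circ\Phi)=0$. These functions commute, and a finite sum of them is positive on $\Phi^{-1}(Q)$.

2. Take a compactly supported Hamiltonian on $D(A)$ whose flow carries one circle to the other. Pull it back to $N$, and extend it to an invariant Hamiltonian with compact support in $W$. The resulting flow carries one preimage to the other.
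\end{proof}

\subsection{Symmetric probes in $F$}

The \emph{facet functions} $\ell_1,\dots,\ell_6$ of the polytope (\ref{polytope}) are $1+x$, $1+y$, $1\pm u$ and $1\pm z$. The vertices have $z=\pm1$ and
$$(x,y)\in\{(-1,0),\ (0,-1),\ (2,-1),\ (-1,2)\}.$$

Let $e\in\Z^3$, put $n_l=d\ell_l(e)$, and suppose that $n_i=1$ and $n_j=-1$. Let $U\subset\Delta$ be the relatively open set of points $p$ such that the segment $(p+\R e)\cap\Delta$ misses every facet $\ell_l=0$ with $l\ne i,j$ and $n_l\ne0$. The reflection
$$R(p)=p+\big(\ell_j(p)-\ell_i(p)\big)e$$
reverses each of these segments. The next lemma is a version of the symmetric probe construction \cite{ABM,Br}.

\begin{lemma}\label{probe}
For each smooth function $K$ with compact support in $U$ there is $\phi\in\Ham(F)$ such that $K\circ\mu\circ\phi=K\circ R\circ\mu$.
\end{lemma}

\begin{proof}
Present $F$ as the Delzant reduction of $\C^6$, so that $r_l=\pi|\xi_l|^2$ descends to $\ell_l$. On the set where $\xi_l\ne0$ for all $l\ne i,j$ with $n_l\ne0$, put
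$$\xi_i'=\xi_i\prod_{l\ne i,j}e^{2\pi\sqrt{-1}\,n_l\theta_l},\qquad r_l'=r_l-n_lr_i\quad(l\ne i,j).$$
Together with $\xi_j$ and the angles $\theta_l$, these are again symplectic coordinates; the coordinates $\xi_l$ with $n_l=0$ are unchanged. The flow of ${\rm Im}(\xi'_i\bar\xi_j)$ rotates the pair $(\xi_i',\xi_j)$. It preserves $r_i+r_j$ and all $r'_l$, and at a certain time it exchanges $r_i$ and $r_j$.

The function $\xi'_i\bar\xi_j$ has weight $(n_1,\dots,n_6)$, which is trivial on the torus by which we reduce. So the flow descends to $\mu^{-1}(U)$, preserves the preimage of each segment, and at that time covers $R$. Now multiply the Hamiltonian by a cut-off function supported in $U$, constant along the segments and equal to $1$ near the support of $K$.
\end{proof}

We will use the following six reflections.
\begin{center}
\begin{tabular}{c|c|c|c|c}
 & $e$ & $\ell_i,\ \ell_j$ & $U$ & effect\\ \hline
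$R_1$ & $(1,0,0)$ & $1+u,\ 1-u$ & $y<0$ & $(y,u,z)\mapsto(y,-u,z)$\\
$R_2$ & $(0,1,0)$ & $1+u,\ 1-u$ & $x<0$ & $(x,u,z)\mapsto(x,-u,z)$\\
$R_3$ & $(0,1,0)$ & $1+y,\ 1-u$ & $x>0$ & $(y,u,z)\mapsto(-u,-y,z)$\\
$R_4$ & $(1,0,1)$ & $1+z,\ 1-u$ & $x>z,\ u>z$ & $(y,u,z)\mapsto(y,-z,-u)$\\
$R_5$ & $(1,-1,0)$ & $1+x,\ 1+y$ & $\Delta$ & $(x,y,z)\mapsto(y,x,z)$\\
$R_6$ & $(0,0,1)$ & $1+z,\ 1-z$ & $\Delta$ & $(x,y,z)\mapsto(x,y,-z)$
\end{tabular}
\end{center}
For example, the domain of $R_4$ is read off from the identities
$$1+x=(1+z)+(x-z),\quad 1+u=(1+z)+(u-z),\quad 1-z=(1-u)+(u-z).$$

\section{From commutators to symplectic forms}\label{formsec}

For a bundle $\pi:M\to\Sigma_g$ with symplectic fibres, let $c_1^v$ be the first Chern class of the vertical tangent bundle, and let $\ff$ be the class dual to a fibre. If the fibre is simply connected, a class in $H^2(M,\R)$ that vanishes on the fibre is a multiple of $\ff$.

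\begin{proposition}\label{form}
Suppose that $\bw\le\cl{ku-c}$, where $\bw$ is a product of $g$ commutators, $k$ is a positive integer and $c>2g-2$. Then $M_{g,k}$ has a symplectic form $\Omega$ as in Theorem \ref{main}, which makes it a Hamiltonian fibration. For any $A<c-(2g-2)$ one can arrange that $(M_{g,k},\Omega)$ contains the symplectic product $D(A)\times F$.
\end{proposition}

\begin{proof}
{\it Step 1: a closed form.} Write $\Sigma_g=\Sigma^\circ\cup([0,1]\times S^1)\cup D$. Here $D$ is a disc, and $\Sigma^\circ$ is a disc with $2g$ bands attached in the standard pattern. Orient $\Sigma_g$ by the form $ds\wedge dt$ on the cylinder.

Represent the $2g$ entries of the commutators by Hamiltonians that vanish for $t$ near $0$ and $1$. On $\Sigma^\circ\times F$ take the closed form that equals $\omega$ over the disc and $\omega+dH\wedge dt$ over each band, where $t$ is the coordinate along the band and $H$ is the Hamiltonian assigned to it. The fourth power of this form vanishes. Near the boundary the form is $\omega+dW\wedge dt$, where $W$ is a concatenation of these Hamiltonians and of their reverses. We assign the Hamiltonians to the bands so that $\cl W=\bw$.

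Choose $P\ge0$, vanishing for $t$ near $0$ and $1$, with $\bw\cl P=\cl{ku-c}$. Then $G=W\#P$ satisfies $G\ge W$. It has the same mean as $ku-c$, and it generates a loop homotopic to the loop generated by $ku$. Over the cylinder take the form
$$\omega+dK\wedge dt,\qquad K=(1-\beta(s))W+\beta(s)G,$$
where $\beta$ is non-decreasing, equal to $0$ near $0$ and to $1$ near $1$. Its fourth power is $4\,\partial_sK\,ds\wedge dt\wedge\omega^3\ge0$. The map $(t,q)\mapsto(t,\phi_G^t(q))$ pulls $\omega+dG\wedge dt$ back to $\omega$. Use it to attach $D\times F$, equipped with the form $\omega$.

We obtain a bundle $\pi:M\to\Sigma_g$ and a closed form $\Omega_0$ on $M$, equal to $\omega$ on the fibres and with Hamiltonian holonomy. Since $W$ has mean zero,
\begin{equation}\label{volume}
\Omega_0^4\ge0,\qquad \int_M\Omega_0^4=4\int_F(ku-c)\,\omega^3.
\end{equation}

{\it Step 2: the cohomology class.} The same gluing with the form $\omega$ over $\Sigma^\circ$, with $W=0$ and with $G=ku$ gives an isomorphic bundle. Let $\tau$ be the class of the resulting closed form. Then $\tau^4=4\int_Fku\,\omega^3$.

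Each vertex $v$ of $\Delta$ gives a section of this bundle, on which $\tau$ takes the value $ku(v)$. At the corresponding fixed point the circle action generated by $u$ has a single non-zero weight, which is $\pm1$ and changes sign with $u(v)$. So $c_1^v$ takes the value $\epsilon ku(v)$ on the section, with a sign $\epsilon$ independent of $v$. The class $\tau-c_1^v$ is a multiple of $\ff$, so it takes the same value on all sections. As $u(v)$ takes both values $\pm1$, we get $\epsilon=1$ and $\tau=c_1^v$.

The normal bundle of the divisor $\{u=1\}$ therefore has degree $k$ along $\Sigma_g$, which identifies $M$ with $M_{g,k}$. Comparing $\tau^4$ with (\ref{volume}) gives $[\Omega_0]=c_1^v-c\,\ff$.

{\it Step 3: the symplectic form.} Let $\sigma$ be an area form on $\Sigma_g$ of total area $c-(2g-2)$, for which $D$ has area greater than $A$. Put $\Omega=\Omega_0+\pi^*\sigma$. Then $\Omega^4=\Omega_0^4+4\pi^*\sigma\wedge\Omega_0^3>0$. The symplectic complement to the fibres is isomorphic to $\pi^*T\Sigma_g$ as an oriented bundle, so
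$$c_1(M,\Omega)=c_1^v+(2-2g)\ff=[\Omega].$$
Over $D$ the form $\Omega$ is a product.

Finally, the coupling construction for a Hermitian line bundle on $\Sigma_g$ gives a K\"ahler form $\Omega'$ on $M_{g,k}$ that equals $\omega$ on the fibres. For $T$ large, all the forms $(1-s)\Omega+s\Omega'+T\pi^*\sigma$ with $0\le s\le 1$ are symplectic. The forms $\Omega+T\pi^*\sigma$ and $\Omega'+T\pi^*\sigma$ are symplectic for all $T\ge0$. So $\Omega$ and $\Omega'$ are deformation equivalent.
\end{proof}

\section{The lantern relation: proof of Theorem \ref{lantern}}\label{lanternsec}

\subsection{Commutators in the disc}

Write $s_+=\max(s,0)$ and put
$$h(r)=\big(\tfrac32-r\big)_++3\big(\tfrac12-r\big)_+-3(1-r)_+ .$$
After smoothing, $(b-r)_+$ generates a Dehn twist along the circle that bounds area $b$. So $h$ records the lantern relation in a disc that is almost filled by three holes of area $\frac12$. The count of commutators below follows the use of the lantern relation in \cite{BKM}.

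\begin{lemma}\label{disc}
For each odd $N>0$ there is a compactly supported Hamiltonian $K$ on $D(\frac32)$ such that $|K_t-Nh(r)|\le1$ and $\phi^1_K$ is a product of $(N+13)/2$ commutators in $\Ham_c(D(\frac32))$.
\end{lemma}

\begin{proof}
{\it Step 1.} Let $P$ be a disc with three holes, and consider the mapping class group of diffeomorphisms supported in its interior. The lantern relation \cite[Section 5.1]{FM} reads
$$T_0T_1T_2T_3=T_4T_5T_6 .$$
Here $T_0$ is the Dehn twist along the outer boundary, each of $T_1,T_2,T_3$ is the twist around one hole, and each of $T_4,T_5,T_6$ is a twist around two holes. The twists $T_0,\dots,T_3$ are central. With a suitable numbering the relation holds for either handedness. We use the handedness of the twists generated by $(b-r)_+$.

Let $a,b,(ab)^{-1}$ be the boundary loops of a pair of pants. The cyclic cover given by $a,b\mapsto1\in\Z/N$ has three boundary components and Euler characteristic $-N$, so its genus is $(N-1)/2$. Hence, for any elements $a,b$ of a group, a product of suitable conjugates of $a^{-N}$, $b^{-N}$ and $(ab)^N$ is a product of $(N-1)/2$ commutators. Take $a=T_4$ and $b=T_5$. We find that a product of conjugates of the seven elements
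\begin{equation}\label{seven}
T_0^N,\ T_1^N,\ T_2^N,\ T_3^N,\ T_4^{-N},\ T_5^{-N},\ T_6^{-N}
\end{equation}
is a product of $(N-1)/2$ commutators.

{\it Step 2.} Give $P$ an area form of total area $1$. By Moser's argument, the inclusion of the area-preserving diffeomorphisms supported in the interior into all diffeomorphisms supported in the interior is a bijection on $\pi_0$. Represent all the mapping classes in Step 1 by area-preserving maps. For $T_j$ use a standard twist $(s,\theta)\mapsto(s,\theta+\beta(s))$ of an annulus with area form $ds\wedge d\theta$, with $\beta$ monotone.

The relation of Step 1 then holds up to a factor $\psi$, which is isotopic to the identity through area-preserving maps supported in the interior. Since the boundary circles generate $H_1(P)$, this isotopy has a Hamiltonian $\Psi$. It is locally constant near $\partial P$, and we take it to vanish near the outer boundary.

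{\it Step 3.} Keep all these maps fixed, and multiply the area form of $P$ by a small $\delta>0$. Fill each hole with a disc of area $\frac12-\delta$, and embed the resulting disc, of area $\frac32-2\delta$, in $D(\frac32)$. All our maps extend by the identity to elements of $\Ham_c(D(\frac32))$. Now $\psi$ is generated by $\delta\Psi$, extended by constants.

Each $T_j$ is conjugate in $\Ham_c(D(\frac32))$ to the time-one map of a smooth function $h_j(r)$ with $|h_j(r)-(b_j-r)_+|=O(\delta)$, where
$$b_0=\tfrac32,\qquad b_1=b_2=b_3=\tfrac12,\qquad b_4=b_5=b_6=1.$$
Replace the conjugates of the elements (\ref{seven}) by the corresponding powers of these radial maps. This costs seven more commutators. So the time-one map of
$$K=\big(N(h_0+h_1+h_2+h_3-h_4-h_5-h_6)\big)\#(\delta\Psi)$$
is a product of $(N-1)/2+7$ commutators. As $\delta\to0$, $K$ converges uniformly to $Nh$.
\end{proof}

\subsection{Extension to $F$}

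The facet functions
$$r_1=1+x,\qquad r_2=1-u,\qquad r_3=1+z$$
vanish at a vertex of $\Delta$. The other three are $3-r_1-r_2$, $2-r_2$ and $2-r_3$, and they are positive when all $r_i<\frac32$. So the toric chart at this vertex gives an embedding $D(\frac32)^3\subset F$, on which the $r_i$ are the radial coordinates.

Let $A<\frac32$, and let $H$ be a Hamiltonian with compact support in $D(A)$. We say that a Hamiltonian $\hat H$ on $F$ \emph{extends} $H$ if
$$\hat H_t=H_t(\xi_1)+H_t(\xi_2)+H_t(\xi_3)\quad\text{on }D(A)^3.$$
Extensions exist, since the right-hand side can be cut off inside $D(\frac32)^3$. The flow of an extension preserves $D(A)^3$ and acts on each factor by the flow of $H$. Hence products and inverses of extensions are extensions.

\begin{lemma}\label{extend}
Let $K$ be a compactly supported Hamiltonian on $D(\frac32)$ such that $\phi_K^1$ is a product of $g$ commutators in $\Ham_c(D(\frac32))$. For $A$ close to $\frac32$, there is an extension $\hat K$ of $K$ such that $\cl{\hat K}$ is a product of $g$ commutators in $\cG$.
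\end{lemma}

\begin{proof}
Write $K=W\#L$, where $W$ is a product of $g$ commutators in the group of compactly supported Hamiltonians and $L$ generates a loop. Extend the entries of the commutators in any way. It remains to find an extension $\hat L$ of $L$ with $\cl{\hat L}=1$.

The loop is contractible. So there is a smooth family $\psi_{s,t}$ with $\psi_{1,t}=\phi_L^t$ and $\psi_{0,t}=\psi_{s,0}=\psi_{s,1}={\rm id}$. Take $A$ so large that all the supports lie in $D(A)$. Let $S_{s,t}$ be the compactly supported Hamiltonian of $s\mapsto\psi_{s,t}$; it vanishes for $t=0,1$. Differentiating this flow with respect to the parameter $t$ gives
\begin{equation}\label{duhamel}
L_t=\int_0^1(\partial_tS_{s,t})\circ\psi_{s,t}\circ\psi_{1,t}^{-1}\,ds .
\end{equation}
Extend $S_{s,t}$ to $\hat S_{s,t}$ using a fixed cut-off function, and let $s\mapsto\hat\psi_{s,t}$ be its flow. Then $t\mapsto\hat\psi_{1,t}$ is a contractible loop in $\Ham(F)$. It is generated by the Hamiltonian $\hat L$ given by (\ref{duhamel}) with $\hat S$ and $\hat\psi$ in place of $S$ and $\psi$. This Hamiltonian extends $L$, and it has mean zero because $\hat S_{s,0}=\hat S_{s,1}=0$.
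\end{proof}

\begin{proof}[Proof of Theorem \ref{lantern}]
Apply Lemmas \ref{disc} and \ref{extend} with $N=209$ and $A>\frac54$. Then $\bw=\cl{\hat K}$ is a product of $111$ commutators, and $\hat K\ge209\sum_ih(r_i)-3$ on $D(A)^3$. This polydisc contains $\mu^{-1}(\frac1{11}\Delta)$. So there is a smooth function $f$ on $\Delta$ with $f\le\hat K$ everywhere and
$$f\ge209\sum_ih(r_i)-4\quad\text{on }\tfrac1{11}\Delta .$$
In particular $\cl f\le\bw$.

For $0\le s\le\frac12$ we have $h(1+s)=\frac12-s$ and $h(1-s)=\frac12-2s$. At the eight points $\lambda v$, the coordinate $x$ runs twice through the values $-\lambda,0,2\lambda,-\lambda$. Each of $u$ and $z$ takes the values $\pm\lambda$ equally often. So for $\lambda\le\frac1{11}$ each $h(r_i)$ has average $\frac12-\frac32\lambda$ over these points, and
$$\bar f(\lambda)\ge209\big(\tfrac32-\tfrac92\lambda\big)-4\ge209\cdot\tfrac{12}{11}-4=224 .$$
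\end{proof}

\section{Invariant quasi-states on $F$: proof of Theorem \ref{states}}\label{statesec}

In this section $\zeta$ is an invariant quasi-state on $F$ with $\zeta(u)\le0$. Its restriction to smooth functions on $\Delta$ is linear and positive, so it is given by a probability measure $\nu$ on $\Delta$. Comparison with bump functions on $\Delta$ shows that:
\begin{itemize}
\item a compact set disjoint from $\mu^{-1}({\rm supp}\,\nu)$ is negligible;
\item if $\mu^{-1}(p)$ is negligible, then $p\notin{\rm supp}\,\nu$.
\end{itemize}

\subsection{Reduction to the vertex rays}

\begin{lemma}\label{rays}
There is a probability measure $\kappa$ on $[0,1]$ such that $\int f\,d\nu=\int\bar f\,d\kappa$ for all continuous functions $f$ on $\Delta$.
\end{lemma}

\begin{proof}
By Lemma \ref{probe}, each reflection $R_i$ preserves the restriction of $\nu$ to its domain. Using $R_1$ and $R_2$, we see that $u$ has integral zero over each of the sets $\{y<0\}$ and $\{x<0\}$. By inclusion and exclusion,
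$$0\ge\int_\Delta u\,d\nu=\int_{\{x,y\ge0\}}|u|\,d\nu+\int_{\{x,y<0\}}|u|\,d\nu .$$
So the sets $\{x,y\ge0,\ u>0\}$ and $\{x,y<0\}=\{u<y<0\}$ have measure zero.

The reflection $R_1$ maps the second set onto $\{u>-y>0\}$. Together with the first set, this covers $\{u>|y|\}$. In turn $R_3$ maps $\{u>|y|\}$ onto $\{-y>|u|\}$. So in the region $y<0$ the measure is concentrated on $u=\pm y$. By $R_5$, in the region $x<0$ it is concentrated on $u=\pm x$. Thus $\nu$ is concentrated on $X\times[-1,1]$, where $X\subset\R^2$ is the union of the segments from $0$ to $(-1,0)$, $(0,-1)$, $(2,-1)$ and $(-1,2)$.

Consider the points $(x,y,z)=(2s,-s,z)$ with $s\ge0$, $z\le0$ and $z\ne-s$. They lie in the domain of $R_4$. Their images have $(y,u)=(-s,-z)$, and so lie outside $X\times[-1,1]$. Hence these points form a set of measure zero. Applying $R_6$, $R_1$ and $R_5$, we conclude that $\nu$ is concentrated on the vertex rays. The same three reflections connect any two of the eight rays (with the origin removed) and preserve the parameter $\lambda$. So all the rays carry the same measure.
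\end{proof}

\subsection{Turning a corner}

On $\C^2$ put $m=r_1-r_2$. The next lemma passes from the circle action of $r_2$ to that of $r_1$, by way of a Chekanov torus instead of a Clifford torus. It is a local form of a nodal slide \cite{Sy}; compare the torus fibrations in \cite[Section 5]{Au}.

\begin{lemma}\label{corner}
Let $a,\varepsilon>0$. There are an open interval $I\ni a$, an open set
$$V\subset\{|m|<\varepsilon,\ \min(r_1,r_2)<a+\varepsilon\}\subset\C^2$$
and a smooth function $b$ on $V$ with the following properties.
\begin{enumerate}
\item The map $(m,b):V\to(-\varepsilon,\varepsilon)\times I$ is the moment map of a free $T^2$-action, and each fibre is one orbit.
\item We have $b=r_2$ where $m\ge\varepsilon/2$, and $b=r_1$ where $m\le-\varepsilon/2$.
\item The fibre over $(0,a)$ is the preimage of a circle that bounds a disc of area $a$ in the reduced cylinder $\{r_1=r_2>0\}/S^1$.
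\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta=\theta_1+\theta_2$. The symplectic form is
$$dm\wedge d\theta_1+dr_2\wedge d\theta=-dm\wedge d\theta_2+dr_1\wedge d\theta .$$
Let $w_+,w_-\in\C$ have polar coordinates $(r_2,\theta)$ and $(r_1,\theta)$ respectively. Then $(m,\theta_1,w_+)$ is a symplectic chart on $\{r_1>0\}$, and $(m,-\theta_2,w_-)$ is a symplectic chart on $\{r_2>0\}$. They identify the reduced spaces of $m$ with $\C$, for $m>0$ and for $m<0$ respectively.

Let $E$ be the closure of $D(a+\varepsilon/2)$. Choose a symplectic embedding $\iota$ of $E$ into the annulus $\{\varepsilon/8<r<a+7\varepsilon/8\}$ of the $w_+$-plane. For $|m|<\varepsilon/8$, this defines an embedding $\iota_m$ of $E$ into the reduced space at level $m$, whose image lies in both charts. The space of symplectic embeddings of $E$ into $D(a+\varepsilon)$ is connected. So, keeping $\iota_m$ for $m$ near $0$, we can continue it to a smooth family for $|m|<\varepsilon$. We take it to have image in $D(a+\varepsilon)$ in the $w_\pm$-plane for $\pm m>0$, and to be the inclusion for $|m|\ge\varepsilon/2$.

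Define $b=r\circ\iota_m^{-1}$, and let $V=b^{-1}(I)$ for a small interval $I$. Properties 2 and 3 are clear. In either chart the flow of $b$ fixes $m$, and in time $1$ it moves $w_\pm$ once around a level curve $\{b=b_0\}$. Meanwhile the remaining angle changes by $\pm\oint\partial_mb\,dt$. Up to sign, this is the derivative in $m$ of the area enclosed by the curve. That area equals $b_0$, so the change is zero. This proves property 1.
\end{proof}

\subsection{A long probe}

\begin{proposition}\label{long}
Let $v=(-1,2,-1)$ and $\frac1{11}<\lambda\le1$. Then $\mu^{-1}(\lambda v)$ is negligible.
\end{proposition}

\begin{proof}
By Lemma \ref{rays}, a compact set whose image in $\Delta$ misses the vertex rays is negligible. For $\lambda=1$ the fibre is a point, which can be moved into such a position. So let $\lambda<1$, and put $a=1-\lambda$.

{\it Step 1: a broken line.} In the coordinates $(x,z)$, the slice $\Pi=\Delta\cap\{u=\lambda\}$ is the rectangle $[-1,1+\lambda]\times[-1,1]$. Its sides are cut out by the facet functions
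$$l_0=1+z,\qquad l_1=1+y,\qquad l_2=1-z,\qquad l_3=1+x .$$
The vertex rays meet $\Pi$ exactly at the four corners
$$p_0=(-\lambda,-\lambda),\quad p_1=(2\lambda,-\lambda),\quad p_2=(2\lambda,\lambda),\quad p_3=(-\lambda,\lambda)$$
of the inner rectangle $\{l_0,\dots,l_3\ge a\}$. This rectangle has perimeter $10\lambda$, and $p_0=\lambda v$.

Let $\Gamma$ be the broken line that starts at $(-1,-\lambda)$, passes through $p_0,p_1,p_2,p_3$, and then runs back towards $p_0$, stopping at distance $\varepsilon$ from it. Its four edges lie on the lines $l_i=a$. Parametrise it by length $s\in[0,L]$. Then $p_0$ corresponds to $s=a$, and $L=a+10\lambda-\varepsilon$. Since $\lambda>\frac1{11}$, for $\varepsilon$ small we have
\begin{equation}\label{length}
L>2a .
\end{equation}

{\it Step 2: a family of tori.} For $i=1,2,3$ put $m_i=l_i-l_{i-1}$. The functions $l_i$, $l_{i-1}$ and $1-u$ are the radial coordinates of the toric chart at a vertex of $\Delta$. Apply Lemma \ref{corner} in the first two coordinates of this chart. On the level $u=\lambda$, the resulting tori project into
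$$\{|m_i|<\varepsilon,\ \min(l_i,l_{i-1})<a+\varepsilon\}\subset\Pi .$$
This set is a thin neighbourhood of the diagonal segment from a corner of $\Pi$ to $p_i$. For small $\varepsilon$ the three neighbourhoods have disjoint closures, and the $i$-th one meets $\Gamma$ only near $p_i$.

Let $\Lambda_s$ be the toric fibre over $\Gamma(s)$, unless $\Gamma(s)$ is within $\varepsilon$ of some $p_i$ with $i\ge1$. In that case let $\Lambda_s$ be the torus $\{m_i=m_i(\Gamma(s)),\ b=a,\ u=\lambda\}$. By Lemma \ref{corner}(2), the two definitions agree at distances between $\varepsilon/2$ and $\varepsilon$. So the $\Lambda_s$ form a smooth family of disjoint tori, which collapses to a circle at $s=0$.

{\it Step 3: a torus action.} Near the tori along the edge $l_i=a$ put $b=l_i$. By Lemma \ref{corner}(2), this agrees with the functions $b$ at the corners. The parameter $s$ also extends to a neighbourhood of the family. Along the four edges it is given by
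$$l_3,\qquad 2+u-2b+l_0,\qquad 4+u-4b+l_1,\qquad 6+2u-6b+l_2,$$
and at the three corners by
$$2+u-b-m_1,\qquad 4+u-3b-m_2,\qquad 6+2u-5b-m_3 .$$
These expressions agree on the overlaps, because $l_0+l_2=2$ and $l_1+l_3=2+u$.

On each piece, $(s,b,u)$ differs from the given moment map by an integral affine isomorphism. Hence there are an open neighbourhood $W$ of $N=\bigcup_{s<L}\Lambda_s$ and small intervals $I\ni a$, $I'\ni\lambda$ such that
$$\Phi=(s,b,u):W\to[0,L)\times I\times I'$$
is a proper moment map for a $T^3$-action, with single orbits as fibres. The subtorus generated by $b$ and $u$ acts freely on its level set $N$. This includes $s=0$, since $x,z,u$ form a basis of the lattice of integral linear functions. The reduced space is the disc $D(L)$, with radial coordinate $s$.

{\it Step 4: $\Lambda_s$ is negligible for $s>a$.} This is clear for the unmodified toric fibres. A modified torus with $m_i\ne0$ projects into a line $\{m_i={\rm const}\}$ in $\Pi$. For $\varepsilon<\lambda$ this line misses $p_0,\dots,p_3$, so the torus is negligible.

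It remains to treat the tori with $m_i=0$. The segment $\{m_i=0\}\subset\Pi$ is parametrised by $l_i\in[0,2]$. It starts at a corner of $\Pi$. Since $\Pi$ has width $2+\lambda$ and height $2$, it ends in the interior of a horizontal side. Over $0<l_i\le2$ the $T^2$-action generated by $m_i$ and $u$ is free, and the reduced space is a disc of area $2$ with centre at $l_i=2$.

By Lemma \ref{corner}(3), our torus is the preimage of a circle that bounds area $a$ in this disc. The circle $l_i=2-a$ bounds the same area. Its preimage is the toric fibre over a point of $\Pi$ with $x\in\{0,\lambda\}$, and this point is not on a vertex ray. So our torus is negligible by Lemma \ref{negligible}(2).

{\it Step 5.} By (\ref{length}), the annulus $\{a<s<L\}\subset D(L)$ contains a closed embedded disc of area $a$. The preimage in $N$ of its boundary is negligible, by Step 4 and Lemma \ref{negligible}(1). By Lemma \ref{negligible}(2), so is the preimage of the circle $s=a$. This preimage is $\mu^{-1}(\lambda v)$.
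\end{proof}

\begin{proof}[Proof of Theorem \ref{states}]
By Proposition \ref{long}, $\lambda v\notin{\rm supp}\,\nu$ for $\lambda>\frac1{11}$. So the measure $\kappa$ of Lemma \ref{rays} is supported in $[0,\frac1{11}]$.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{maincor}}\label{proofsec}

\subsection{Duality}

\begin{proposition}\label{duality}
There are positive integers $g_0,k_0$ and a product $\bw_0$ of $g_0$ commutators in $\cG$ such that $\bw_0\le\cl{k_0u-2g_0-1}$.
\end{proposition}

\begin{proof}
For $\ba\in\cG$ define
$$\cL(\ba)=\inf\{2g+c:\ \ba\le\bw\cl c,\ \ c\in\R,\ \ \bw\text{ a product of $g\ge0$ commutators}\}.$$
The value $\cL(\cl H)$ lies between the mean and the maximum of $H$. The function $\cL$ is monotone and subadditive, and multiplication by a commutator changes it by at most $2$.

Let $\mathcal V$ be the real vector space with one basis vector $e_H$ for each $H\in C^\infty(F)$. Put
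$$\rho\Big(\sum_{i=1}^m a_ie_{H_i}\Big)=\limsup_{T\to+\infty}\frac1T\,\cL\big(\cl{Ta_1H_1}\cdots\cl{Ta_mH_m}\big).$$
This number is finite. Reordering the factors multiplies the product by a number of commutators that is independent of $T$. So $\rho$ is well defined, subadditive and positively homogeneous.

By the Hahn--Banach theorem there is a linear functional $Z\le\rho$ on $\mathcal V$ with $Z(-e_u)=\rho(-e_u)$. Then $\zeta(H)=Z(e_H)$ is an invariant quasi-state, because:
\begin{itemize}
\item $\rho(\pm e_1)=\pm1$;
\item $\rho(e_H-e_K)\le0$ if $H\le K$;
\item $\rho$ vanishes on $\pm(e_{aH+bK}-ae_H-be_K)$ if $\{H,K\}=0$, the corresponding product being trivial;
\item $\rho$ vanishes on $\pm(e_{H\circ\phi}-e_H)$ for $\phi\in\Ham(F)$, the corresponding product being a commutator.
\end{itemize}

Let $f$ be the function of Theorem \ref{lantern}. Then $\zeta(f)\le\rho(e_f)\le\cL(\cl f)\le222$. If $\zeta(u)\le0$, Theorem \ref{states} gives $\zeta(f)\ge224$, a contradiction. Hence $\rho(-e_u)=-\zeta(u)<0$.

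So $\cL(\cl{-k_0u})<-3$ for some positive integer $k_0$. This means that $\cl{-k_0u}\le\bw\cl c$, where $\bw$ is a product of $g$ commutators and $c<-2g-3$. Take $\bw_0=\bw^{-1}$ and $g_0=g+1$.
\end{proof}

The next lemma lets us increase $k$ while keeping the genus fixed.

\begin{lemma}\label{two}
For every $j\ge0$ there is a product $\bw$ of two commutators with $\bw\le\cl{ju+1}$.
\end{lemma}

\begin{proof}
The compact set $Q=\{ju\le-1\}\subset\Delta$ is covered by $\{y<0,\ u<0\}$ and $\{x<0,\ u<0\}$. Choose smooth functions $\chi_1,\chi_2\ge0$ with compact supports in these two sets, such that $\chi_1+\chi_2\le1$, with equality on $Q$. Put $K_i=-ju\chi_i$ and
$$J=(K_1\circ R_1-K_1)+(K_2\circ R_2-K_2).$$
By Lemma \ref{probe}, $\cl J$ is a product of two commutators. Where $u\le0$ we have $J=ju(\chi_1+\chi_2)\le ju+1$. Where $u>0$, at most one of $x,y$ is negative. So there at most one term $K_i\circ R_i$ is non-zero, and $J\le ju$.
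\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Let $g\ge2$, put $m=\lfloor(g-2)/g_0\rfloor$, and let $k\ge mk_0$. Multiply the $m$-th power of the inequality of Proposition \ref{duality} by the inequality of Lemma \ref{two} with $j=k-mk_0$. We get
$$\bw\le\cl{ku-c},\qquad c=m(2g_0+1)-1,$$
where $\bw$ is a product of $mg_0+2\le g$ commutators. Since $mg_0\ge g-1-g_0$, we have
\begin{equation}\label{room}
c-(2g-2)\ge m-2g_0-1 .
\end{equation}
The right-hand side tends to infinity with $g$. So Proposition \ref{form} applies for all large $g$ and all $k\ge k_0g$.
\end{proof}

\subsection{Proof of Corollary \ref{maincor}}

\begin{proof}
1. Clearly $\pi_1(M_{g,k})=\pi_1(\Sigma_g)$ and $b_2(M_{g,k})=4$. The Chern classes of $\Omega$ are those of the complex structure, so the Todd genus is $\chi(\cO_{M_{g,k}})=1-g$. We have ${\rm vol}(\Delta)=8$ and $\int_\Delta u=\frac43$. So the proof of Proposition \ref{form} gives
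$$c_1^4(M_{g,k})=4!\int_\Delta(ku+2-2g)=32k-384(g-1).$$

Let us show that the integral cohomology ring determines $k$. Its quotient by the ideal generated by $H^1$ is $H^*(F)$. Up to sign, $H^2(F)$ has three primitive classes of square zero. Two of them are pulled back from the two copies of $\CP^1$. The third is the sum of the two invariant sections of $\mathbb F_1\to\CP^1$.

Let $\alpha,\beta\in H^2(M_{g,k})$ restrict to classes in this list. The number $\alpha^3\beta$ does not change when multiples of $\ff$ are added to $\alpha$ or $\beta$. The first two classes have lifts of square zero. The third lifts to the sum of the two disjoint sections of $\PP(\cO\oplus\cO(1,k))$, whose normal bundles are $\cO(1,k)^{\pm1}$. On this threefold the sum has cube $2k+2k$. Hence the maximum of $|\alpha^3\beta|$ is $4k$.

2. By (\ref{room}) and Proposition \ref{form}, for $g$ large $M_{g,k}$ contains $D(A)\times\CP^1\times\mathbb F_1$ with $A$ as large as we like. The sphere has area $2$. So $M_{g,k}$ contains $b-4$ disjoint copies of $B\times\mathbb F_1$, where $B=\{r_1+r_2<\frac32\}\subset\C^2$. Replace each $B$ by its symplectic blow-up with an exceptional sphere of area $1$. This subtracts the classes of the exceptional divisors from both $c_1$ and $[\Omega]$. The result is a symplectic Fano manifold with $b_2=b$.

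3. Take $M_{g,k}\times\CP^{n-4}$, with a circle acting on the second factor.
\end{proof}

\section{Proof of Theorem \ref{six}}\label{sixsec}

We use Entov's bound on commutators \cite{En}, and recall its derivation in order to keep track of the constant.

Let $(Y,\omega)$ be a del Pezzo surface with $[\omega]=c_1(Y)$. Let $\mathcal A=H^*(Y,\C)$ carry the Poincar\'e pairing $(\cdot,\cdot)$ and the quantum product with the Novikov variable set to $1$. Let $E=\sum_i\beta_i*\beta_i^\vee$, where $\beta_i$ and $\beta_i^\vee$ are any dual bases. By \cite{HKLY}, quantum multiplication by $c_1(Y)$ has a simple eigenvalue. So $\mathcal A$ has a direct factor $\C$. The class $E$ has a non-zero component in this factor, and hence $E^g\ne0$ for all $g$.

If $G$ generates a loop in $\Ham(Y)$, the gluing of Proposition \ref{form} with $g=0$ and $W=0$ gives a bundle $M_G\to S^2$ with a closed form $\Omega_G$. Call $\cl G$ a \emph{normalised loop} if $[\Omega_G]=c_1^v$. The inverse of a normalised loop is normalised.

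Identify $\mathcal A$ with the degree zero part of quantum cohomology, using a variable of degree $2$ and area $1$. Floer theory gives spectral invariants $\mathsf c(\alpha,\ba)\in\R$ for $0\ne\alpha\in\mathcal A$ and $\ba\in\cG(Y)$. We choose signs so that they increase with the Hamiltonian, and put $\mathsf c(0,\ba)=-\infty$. They have the following standard properties; see \cite[Chapter 12]{MS} and \cite{EP1,Se}.
\begin{enumerate}
\item The sets $\{\alpha:\mathsf c(\alpha,\ba)\le s\}$ are linear subspaces, and $\mathsf c(\alpha*\beta,\ba\bb)\le \mathsf c(\alpha,\ba)+\mathsf c(\beta,\bb)$.
\item $\mathsf c(\alpha,\cdot)$ is monotone and conjugation invariant, and $\mathsf c(\alpha,\ba\cl s)=\mathsf c(\alpha,\ba)+s$ for $s\in\R$.
\item (Poincar\'e duality.) $\mathsf c(\alpha,\ba^{-1})=2-\min\{\mathsf c(\beta,\ba):(\alpha,\beta)\ne0\}$.
\item If $\ba$ is a normalised loop and $\alpha\neq 0$, then $\mathsf c(\alpha,\ba)=\mathsf c(S*\alpha,1)\ge0$, where $S\in\mathcal A$ is the (invertible) Seidel element.
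\end{enumerate}

\begin{lemma}\label{entov}
Let $\ba$ be a normalised loop and $\bw$ a product of $g$ commutators. If $\ba\cl c\le\bw$, then $c\le2g$.
\end{lemma}

\begin{proof}
Given $\bb\in\cG(Y)$, choose a basis $\beta_i$ adapted to the filtration by $\mathsf c(\cdot,\bb)$. Property 3 gives $\mathsf c(\beta_i,\bb)+\mathsf c(\beta_i^\vee,\bb^{-1})=2$. A commutator is the product of some $\bb$ with a conjugate of $\bb^{-1}$. So $\mathsf c(E,\cdot)\le2$ on commutators, by properties 1 and 2. Hence $c\le \mathsf c(E^g,\ba\cl c)\le \mathsf c(E^g,\bw)\le2g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{six}]
Suppose that a symplectic Fano $6$-manifold $(M,\Omega)$ is a Hamiltonian fibration $\pi:M\to\Sigma_g$ with $g\ge1$. The fibre $(Y,\omega)$ is a symplectic Fano $4$-manifold, hence a del Pezzo surface. Orient the base by the horizontal part of $\Omega$. Choose an area form $\sigma$ of small total area $\varepsilon>0$, such that $\Omega_0=\Omega-\pi^*\sigma$ still satisfies $\Omega_0^3\ge0$. Then $[\Omega_0]=c_1^v-c\,\ff$, with $c=2g-2+\varepsilon$. We claim that $c\le2g$.

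Cut $\Sigma_g$ along $2g$ standard loops to obtain a disc, and trivialise the bundle over it by radial parallel transport. In polar coordinates $(s,t)$ we have $\Omega_0=\omega+dK\wedge dt$, where $K=0$ at the centre and $\partial_sK\ge0$. So the holonomy around the boundary is the time-one map of $P=K|_{s=1}\ge0$. It is also a product of $g$ commutators in $\Ham(Y)$. Hence $\cl P=\bw\cl G$, where $\bw$ is a product of $g$ commutators and $G$ generates a loop.

The bundle $M$ is the fibre sum of $\Sigma_g\times Y$ and $M_G$, so $(c_1^v)^3$ is the same for $M$ and $M_G$. Since $P$ and $G$ have equal means, $\int\Omega_0^3=\int\Omega_G^3$. It follows that $[\Omega_G]=c_1^v-c\,\ff$, so that $\cl{G+c}$ is normalised. As $\cl{G+c}^{-1}\cl c\le\bw$, the claim follows from Lemma \ref{entov}.

Now apply the same argument to the pull-back of $\Omega_0$ to a connected $d$-fold cover of $\Sigma_g$, which has genus $d(g-1)+1$. We get
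$$d(2g-2+\varepsilon)\le2d(g-1)+2 .$$
This is false for $d>2/\varepsilon$.
\end{proof}

\end{document}
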